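\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\U{\mathsf{U}}
\def\PU{\mathsf{PU}}
\def\bZ{\mathbb{Z}}
\def\bC{\mathbb{C}}
\def\bE{\mathbb{E}}
\def\bP{\mathbb{P}}
\def\cD{\mathcal{D}}
\def\cP{\mathcal{P}}
\def\cU{\mathcal{U}}
\def\cO{\mathcal{O}}
\def\tC{\widetilde{C}}
\def\oC{\overline{C}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Chains and Anosov representations]{Anosov representations in every
component of the $\PU(p,q)$-character variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

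\begin{abstract}
We prove that for $p+q\geq 3$ every connected component of the space of
representations of a closed surface group in $\PU(p,q)$ contains an Anosov
representation. If the Toledo invariant is not maximal, it can be chosen to be
projective Anosov and to come from a system of Hodge bundles. The proof rests
on a new criterion for the Anosov property, which applies to a family of cyclic
Higgs bundles in arbitrary real rank.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be the fundamental group of a closed orientable surface of genus
$g\geq2$. In this article we show that for $p+q\geq3$ every connected component
of $\Hom(\Gamma,\PU(p,q))$ contains an Anosov representation, and therefore a
discrete and faithful one (Theorem~\ref{thm:main}). There is no restriction on
the genus, the signature or the degrees. In a non-maximal component the
representation can be taken to be projective Anosov, and to be the monodromy of
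a system of Hodge bundles on any prescribed Riemann surface.

The components themselves were determined by Bradlow, Garc\'ia-Prada, Gothen
and Heinloth \cite{BGGH}, completing \cite{BGG03}. It is natural to ask which
of them contain discrete and faithful representations. For $\PU(1,1)$ only the
two maximal ones do \cite{Gol}. For $\PU(2,1)$, Goldman, Kapovich and Leeb
\cite{GKL} found such representations in all components that lift to
$\mathsf{SU}(2,1)$, and non-liftable examples in certain genera appear in
\cite{AGG,Br}. Kassel and Nolte \cite{KN} recently showed that in higher rank
the Anosov property can restrict the topological type. For instance one
component for $\mathsf{SL}_3(\mathbb R)$ contains no Anosov representation. In
some components for $\PU(p,q)$ one obtains examples from direct sums with a
Fuchsian representation. This is of no help when rank and degree are coprime,
since then all representations in the component are irreducible.

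We use Higgs bundles of the shape
\[
A\xrightarrow{\ \alpha\ }B\xrightarrow{\ \beta\ }P\xrightarrow{\ \psi\ }N
\xrightarrow{\ \delta\ }A,
\]
where $A$ and $B$ are line bundles, $\alpha$ is an isomorphism, and $P$ and $N$
have arbitrary rank. We prove that every stable Higgs bundle of this shape has
projective Anosov monodromy, with the possible exception of maximal
$\U(2,2)$-Higgs bundles (Theorem~\ref{thm:anosov}). The existence theorem for
semistable chains of \cite{BGGH} then provides suitable Higgs bundles of every
non-maximal topological type.

Results of this kind go back to Filip \cite{Fil}, who treated variations of
Hodge structure of type $(1,1,1,1)$. The idea of studying the zeros of one
Hodge component of a flat section is taken from there. The case $\psi=0$ of our
criterion belongs to the minimal Slodowy slices of Bronstein, Davalo and Li
\cite{BDL}, whose monodromy they prove to be Anosov; see also Yu and Zhang
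\cite{YZ}. This case includes real rank one, but it only reaches Toledo
invariants $|\tau|\leq2(g-1)$, while the Milnor--Wood bound is
$\min(p,q)(g-1)$. Allowing $\psi\neq0$, Li and Zhang \cite{LZ} obtained
quasi-isometric embeddings in real rank two. The key problem for us is to allow
$\psi\neq0$ in arbitrary rank. We replace the gradient estimates and the nested
cones of these papers by an argument in the plane. Every maximal non-positive
subspace of $\bC^{p,q}$ defines a vector field on the universal cover of the
surface. This field has positive divergence and its zeros are sources, which
forces its trajectories to be quasi-geodesics with a common origin.

Section~\ref{sec:setup} fixes the notation and states the results that we
quote. Section~\ref{sec:estimates} contains estimates for the Higgs field. In
Section~\ref{sec:fields} we study the vector fields, and in
Section~\ref{sec:anosov} we deduce the Anosov property. The last section
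applies this to the components of the character variety.

\section{Recollection on chains and Anosov representations}\label{sec:setup}

\subsection{Definitions and notation}
We fix a compact Riemann surface $C$ of genus $g\geq2$, with canonical bundle
$K$, fundamental group $\Gamma$ and universal cover $\tC$. We put $h:=g-1$ and
write $\oC:=\tC\cup\partial\Gamma$ for the Gromov compactification of $\tC$.
Throughout, $p\geq q\geq1$ and $p+q\geq3$.

Let $(E=V\oplus W,\theta)$ be a polystable $\U(p,q)$-Higgs bundle, where $V$
and $W$ have ranks $p,q$ and degrees $a,b$. Its slope and its Toledo invariant
are
\[
\mu:=\frac{a+b}{p+q},\qquad \tau:=a-p\mu=q\mu-b .
\]
(This $\tau$ is half of the invariant used in \cite{BGG03}.) If $\nabla$ is the
Chern connection of a harmonic metric, then $\nabla+\theta+\theta^*$ is
projectively flat and preserves the form $Q(v)=|v_V|^2-|v_W|^2$. On $\tC$ it
becomes flat after tensoring with a Hermitian line bundle. We denote by $\bE$
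the resulting space of flat sections, on which $Q$ has signature $(p,q)$, and
by $\rho\colon\Gamma\to\PU(p,q)$ the monodromy. The topological type of $\rho$
is the class $[a,b]\in\bZ^2/\bZ(p,q)$.

\begin{theorem}[{\cite{BGG03}, \cite[Theorem 5.1]{BGGH}}]\label{thm:components}
The topological type gives a bijection between the connected components of
$\Hom(\Gamma,\PU(p,q))$ and the classes $[a,b]$ with $|\tau|\leq qh$.
\end{theorem}

A component is called \emph{maximal} if $|\tau|=qh$.

\subsection{Anosov representations}
Let $\sigma_1\geq\sigma_2\geq\cdots$ denote the singular values of a lift to
$\U(p,q)$. For $1\leq k\leq q$, a representation $\rho$ is
\emph{$P_k$-Anosov} if $\log(\sigma_k/\sigma_{k+1})(\rho(\gamma))$ is bounded
below by an increasing affine function of the word length of $\gamma$. Such
representations are discrete and faithful. For $k=1$ they are called
\emph{projective Anosov}. We will use the characterization by asymptotic
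embeddings.

\begin{theorem}[{\cite[Theorem 1.1]{KLP}}]\label{thm:KLP}
Let $\xi$ be a continuous $\rho$-equivariant map from $\partial\Gamma$ to the
null lines of $\bE$, such that $\xi(\zeta)$ and $\xi(\zeta')$ are not
orthogonal for $\zeta\neq\zeta'$. Suppose that whenever
$\gamma_n\to\zeta\in\partial\Gamma$ and $g_n\in\U(p,q)$ lifts
$\rho(\gamma_n)$, every limit point of $g_n/\|g_n\|$ has image $\xi(\zeta)$.
Then $\rho$ is projective Anosov.
\end{theorem}

\subsection{Existence of polystable chains}
By a \emph{chain} we mean a system of Hodge bundles $E=\bigoplus_{i=0}^rE_i$
with maps $E_i\to E_{i-1}\otimes K$. The corresponding chain in the sense of
\cite{BGGH} is $(E_i\otimes K^{-i})_i$, with stability parameter
$\alpha_{\mathrm{Higgs}}$. The \emph{excess} of a bundle $F$ is
$e(F):=\deg F-\mu\operatorname{rank}F$, where $\mu$ is the slope of $E$. We put
$n_i:=\operatorname{rank}E_i$ and $e_i:=e(E_i)$. In this normalization the
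existence theorem contains the following statement.

\begin{theorem}[{\cite[Theorem 4.1]{BGGH}}]\label{thm:chains}
A polystable chain with given positive ranks and given degrees exists if the
following conditions hold:
\begin{itemize}
\item[(C0)] $e_i-e_{i-1}\leq2hn_i$ whenever $n_i=n_{i-1}$;
\item[(C1)] $e_0+\dots+e_k\leq0$ for $0\leq k<r$;
\item[(C2)] $\sum_{i=k}^{j-1}\big(e_j-e_i-2h(j-i)n_j\big)<0$ whenever $k<j$ and
$n_j<\min\{n_k,\dots,n_{j-1}\}$;
\item[(C3)] $\sum_{i=k+1}^{j}\big(e_i-e_k-2h(i-k)n_k\big)<0$ whenever $k<j$ and
$n_k<\min\{n_{k+1},\dots,n_j\}$.
\end{itemize}
\end{theorem}

A chain $E_1\to E_0\otimes K$ is a \emph{triple}. Its Toledo invariant is
$e_1$.

\begin{theorem}[{\cite[Theorem 4.4]{BGGH}, \cite[Theorem A]{BGG04}}]
\label{thm:triples}
Polystable triples with given positive ranks and given degrees exist if
$0\leq e_1\leq h\min(n_0,n_1)$. Stable ones exist if both inequalities are
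strict.
\end{theorem}

\section{Estimates for cyclic Higgs bundles}\label{sec:estimates}

\begin{definition}\label{def:admissible}
An \emph{admissible} Higgs bundle is a direct sum
$E=A\oplus B\oplus P\oplus N$ of bundles of ranks $1,1,p-1,q-1$, with a Higgs
field whose only components are
\[
\alpha\colon A\to B\otimes K,\quad \beta\colon B\to P\otimes K,\quad
\psi\colon P\to N\otimes K,\quad \delta\colon N\to A\otimes K .
\]
We require that $\alpha$ is an isomorphism and that $E$ is polystable as a
quiver bundle.
\end{definition}

This is a $\U(p,q)$-Higgs bundle with $V=A\oplus P$ and $W=B\oplus N$. It is a
chain if $\psi=0$ or $\delta=0$. By \cite{AG} it carries a harmonic metric for
which the four summands are orthogonal, and we fix such a metric. We write
$\|\psi\|$ for the pointwise operator norm. The next lemma uses the maximum
principle in the way that is customary for cyclic Higgs bundles \cite{DL}.

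\begin{lemma}\label{lem:estimates}
An admissible Higgs bundle satisfies $|\beta|+|\delta|<2|\alpha|$ everywhere.
Moreover, one of the following holds.
\begin{enumerate}
\item We have $\|\psi\|<|\alpha|$ everywhere.
\item There are non-zero subbundles $P_1\subset P$ and $N_1\subset N$ such that
$\psi\colon P_1\to N_1\otimes K$ is an isomorphism and
$A\oplus B\oplus P_1\oplus N_1$ is a direct summand of $(E,\theta)$. If
$(\beta,\delta)\neq0$, then $P_1$ and $N_1$ are line bundles.
\end{enumerate}
\end{lemma}

\begin{proof}
In a local coordinate $z$ we identify $\alpha,\beta,\psi,\delta$ with their
coefficients of $dz$, and we put $\Delta=\partial_z\partial_{\bar z}$. We
normalize the curvature $R$ of a Hermitian bundle so that
$\nabla_{\bar z}\nabla_zf=-Rf$ for holomorphic sections $f$. Up to a common
scalar term, Hitchin's equations are
\[
R_A=|\alpha|^2-|\delta|^2,\quad R_B=|\beta|^2-|\alpha|^2,\quad
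R_P=\psi^*\psi-\beta\beta^*,\quad R_N=\delta^*\delta-\psi\psi^* .
\]
The quotient $\Psi:=\psi/\alpha$ is a holomorphic section of
$\Hom(P,N)\otimes\Hom(A,B)^{-1}$, and these equations give
\[
\nabla_{\bar z}\nabla_z\Psi=2|\alpha|^2(\Psi\Psi^*\Psi-\Psi)
+\Psi(|\beta|^2-\beta\beta^*)+(|\delta|^2-\delta^*\delta)\Psi .
\]

Put $w:=\|\Psi\|^2$. At a point $x$ with $w(x)>0$, choose unit vectors $u,u'$
with $\Psi u=\sqrt w\,u'$ and $\Psi^*u'=\sqrt w\,u$, and extend them by radial
parallel transport. Then $|\Psi u|^2\leq w$ with equality at $x$, and at $x$ we
have
\begin{equation}\label{eq:bochner}
\Delta|\Psi u|^2=|(\nabla_z\Psi)u|^2+w\Big(2|\alpha|^2(w-1)
+|\beta|^2-|\beta^*u|^2+|\delta|^2-|\delta u'|^2\Big).
\end{equation}
The same formula holds for $\Delta|\Psi^*u'|^2$, with first term
$|(\nabla_z\Psi)^*u'|^2$. At a maximum of $w$ this shows $w\leq1$. It also
shows that $\Delta w\geq2|\alpha|^2(w-1)$ in the barrier sense. By the strong
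maximum principle, either $w<1$ everywhere, which is (1), or $w\equiv1$.

Suppose that $w\equiv1$. Then the left side of \eqref{eq:bochner} is
non-positive at every point, and so is its analogue for $u'$. For every pair
$u,u'$ as above we obtain
\[
(\nabla_z\Psi)u=0,\qquad(\nabla_z\Psi)^*u'=0,\qquad
\im\beta\subset\bC u,\qquad\im\delta^*\subset\bC u'.
\]
The first two equalities show that $\nabla(\Psi^*\Psi)$ vanishes on
$\ker(1-\Psi^*\Psi)$. Hence this kernel is parallel on the open set where its
rank is minimal. The metric is real analytic, so the corresponding parallel
projector extends from a small disc to all of $\tC$. Its image equals the
kernel at a general point, and thus descends to a parallel subbundle
$P_1\subset P$. In the same way $\ker(1-\Psi\Psi^*)$ defines a parallel
subbundle $N_1\subset N$. Now $\Psi$ maps $P_1$ isometrically onto $N_1$ and
maps $P_1^\perp$ to $N_1^\perp$. Together with the two inclusions above, this
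proves (2).

Finally put $\nu_1=|\beta|^2/|\alpha|^2$ and $\nu_2=|\delta|^2/|\alpha|^2$. The
sum $\nu=\nu_1+\nu_2$ is the squared norm of the holomorphic section
$f=(\beta/\alpha,\delta/\alpha)$. We use
$\Delta\log|f|^2\geq-\langle Rf,f\rangle/|f|^2$ and $\|\psi\|\leq|\alpha|$.
Wherever $\nu>0$ this gives
\[
\Delta\log\nu\geq|\alpha|^2\,
\frac{\nu_1(3\nu_1+\nu_2-4)+\nu_2(3\nu_2+\nu_1-4)}{\nu}
\geq2|\alpha|^2(\nu-2).
\]
So either $\nu<2$ everywhere or $\nu\equiv2$. Since
$\Delta\log|\alpha|^2=|\alpha|^2(2-\nu)$, the second possibility would make
$|\alpha|^2$ a flat metric on $C$, which is impossible. Thus
$(|\beta|+|\delta|)^2\leq2\nu|\alpha|^2<4|\alpha|^2$.
\end{proof}

\section{Vector fields attached to non-positive subspaces}\label{sec:fields}

In this section $E$ is an admissible Higgs bundle that satisfies
Lemma~\ref{lem:estimates}(1). We give $C$ the metric $|\eta|:=|\alpha(\eta)|$.
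Then $\alpha$ identifies $TC$ with $\Hom(A,B)$ as a Hermitian holomorphic line
bundle, so it identifies the Levi-Civita connection with $\nabla$.

Let $\cD$ be the compact space of $q$-dimensional subspaces $Z\subset\bE$ on
which $Q\leq0$. This is the closure of the symmetric space of $\U(p,q)$. At
each point of $\tC$, a subspace $Z\in\cD$ is the graph of a map
$U\colon W\to V$ with $\|U\|\leq1$. We write $U_{AB}\colon B\to A$, and so on,
for the blocks of $U$, and we define a vector field on $\tC$ by
\[
X_Z:=-U_{AB}^*\in\Hom(A,B)\cong T\tC .
\]
It vanishes at $x$ if and only if $Z\cap(B\oplus P)_x\neq0$.

\begin{remark}
For the Fuchsian Higgs bundle $A\to B\otimes K$, the space $\cD$ is the closed
disc $\oC$, and $X_Z$ points radially away from $Z$. We will see that the
general case looks the same on a large scale.
\end{remark}

\begin{lemma}\label{lem:field}
There are constants $c,\epsilon,L>0$ such that for all $Z\in\cD$ the field
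$X=X_Z$ satisfies $|X|\leq1$, $|\nabla X|\leq L$ and $\dv X\geq c$, as well as
\[
\langle\nabla_\eta X,\eta\rangle\geq c|\eta|^2\qquad
\text{at all points where }|X|\leq\epsilon .
\]
\end{lemma}

\begin{proof}
Let $\Phi\colon V\to W$ be the restriction of $\theta+\theta^*$. Its blocks are
$\alpha$, $\beta^*$, $\delta^*$ and $\psi$. Since $Z$ is flat, $U$ satisfies
the Riccati equation $\nabla U=-\Phi^*+U\Phi U$. In particular
\begin{multline*}
\nabla_\eta U_{AB}=-\alpha(\eta)^*+U_{AB}\alpha(\eta)U_{AB}
+U_{AB}\beta(\eta)^*U_{PB}\\
+U_{AN}\delta(\eta)^*U_{AB}+U_{AN}\psi(\eta)U_{PB}.
\end{multline*}
From $\|U\|\leq1$ we get $|X|\leq1$ and $|U_{PB}|^2,|U_{AN}|^2\leq1-|X|^2$.
Let $k_1<2$ and $k_2<1$ be the maxima of $(|\beta|+|\delta|)/|\alpha|$ and of
$\|\psi\|/|\alpha|$ on $C$. We use unit frames of $A$ and $B$ at a given point
to view tangent vectors as complex numbers. Taking adjoints, we find
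\[
\nabla_\eta X=(1+\kappa_1X)\,\eta+(\kappa_2-X^2)\,\bar\eta,\qquad
|\kappa_1|\leq k_1\sqrt{1-|X|^2},\quad|\kappa_2|\leq k_2 .
\]
So $\nabla X$ is bounded. The antilinear term has no trace and
$|X|\sqrt{1-|X|^2}\leq\frac12$, hence
\[
\dv X=2\operatorname{Re}(1+\kappa_1X)\geq2-k_1 .
\]
Finally $\langle\nabla_\eta X,\eta\rangle\geq(1-k_2-k_1|X|-|X|^2)|\eta|^2$.
\end{proof}

\begin{lemma}\label{lem:plane}
Let $X$ be a smooth vector field on $\tC$ with the properties listed in
Lemma~\ref{lem:field}, and let $\varphi_t$ be the flow of $-X$. Then $X$ has at
most one zero. Parametrized by arc length, the trajectories
$(\varphi_t(y))_{t\geq0}$ are quasi-geodesics whose constants depend only on
$c,\epsilon,L$. They all converge to the same point of $\oC$. This point is the
zero of $X$ if there is one, and lies in $\partial\Gamma$ otherwise.
\end{lemma}

\begin{proof}
Put $D:=\{|X|\leq\epsilon\}$. In $D$ we have $\frac{d}{dt}|X|^2\leq-2c|X|^2$
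along the flow. So trajectories enter $D$ transversally and never leave it. A
trajectory starting in $D$ has length at most $\epsilon/c$ and converges to a
zero. Every zero is a sink of $\varphi_t$, so its basin is open.

We first linearize the flow along a trajectory, for as long as
$|X|\geq\epsilon$. For a unit vector $\eta$ write
\[
J:=d\varphi_t(\eta)=f(t)X+J^\perp,\qquad J^\perp\perp X .
\]
The flow preserves $X$, and it multiplies areas by at most $e^{-ct}$. Because
$\tC$ has dimension two, this gives $|X|\,|J^\perp|\leq e^{-ct}$. From
$J'=-\nabla_JX$ and $X'=-\nabla_XX$ we obtain
\[
f'|X|^2=-\langle\nabla_{J^\perp}X,X\rangle-\langle J^\perp,\nabla_XX\rangle .
\]
As $|f(0)|\leq1/\epsilon$, there is a constant $C_1=C_1(c,\epsilon,L)$ with
\begin{equation}\label{eq:linear}
|J^\perp|\leq e^{-ct}/\epsilon,\qquad|f'|\leq C_1e^{-ct},\qquad|f|\leq C_1 .
\end{equation}

{\em Case 1 ($X$ has a zero $x$):}
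For $y$ in the basin of $x$, let $T(y)\geq0$ be the first time at which
$\varphi_t(y)\in D$. By transversality $T$ is continuous, and it is smooth
outside $D$. Differentiating $|X(\varphi_{T(y)}(y))|^2=\epsilon^2$ gives
\[
\big(f-dT(\eta)\big)\langle\nabla_XX,X\rangle
=-\langle\nabla_{J^\perp}X,X\rangle
\]
at the point of entry. So $|dT|\leq C_2:=C_1+L/(c\epsilon^2)$.

Suppose that a geodesic starting at $x$ leaves the basin, and let $y$ be its
first point outside. The function $T$ is bounded on the part of the geodesic
before $y$. Therefore $\varphi_t(y)\in D$ for some $t$, and $y$ lies in the
basin of another zero. That basin is open, so it meets the basin of $x$, which
is absurd. Hence the basin of $x$ is all of $\tC$, and $T$ is $C_2$-Lipschitz
on $\tC$. Since $T(\varphi_t(y))=T(y)-t$ for $t\leq T(y)$, we get
\begin{equation}\label{eq:qg}
|t-t'|/C_2\leq d(\varphi_t(y),\varphi_{t'}(y))\leq|t-t'|
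\qquad\text{for }0\leq t,t'\leq T(y).
\end{equation}
The speed on this part of the trajectory lies in $[\epsilon,1]$, and the
remaining part has length at most $\epsilon/c$.

{\em Case 2 ($X$ has no zero):}
Then $D$ is empty. Consider the $1$-forms
$\lambda_0=\langle\,\cdot\,,X\rangle/|X|^2$ and
$\lambda_t=\varphi_t^*\lambda_0$, so that $\lambda_t(\eta)=f(t)$. By
\eqref{eq:linear} they converge uniformly to a form $\lambda$ with
$|\lambda|\leq C_1$ and $\lambda(X)=1$. The $2$-form $d\lambda_0$ is bounded
and the flow contracts areas, so $d\lambda_t\to0$ uniformly. Thus $\lambda=dT$
for a $C_1$-Lipschitz function $T$ with $T(\varphi_t(y))=T(y)-t$. This gives
\eqref{eq:qg} for all $t,t'\geq0$, so every trajectory converges to a point of
$\partial\Gamma$. By \eqref{eq:linear} the differentials $d\varphi_t$ are
uniformly bounded. Any two trajectories therefore stay at bounded distance and
have the same limit.
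\end{proof}

For $Z\in\cD$ let $s(Z)\in\oC$ be the limit point that Lemma~\ref{lem:plane}
attaches to $X_Z$.

\begin{proposition}\label{prop:source}
The map $s\colon\cD\to\oC$ is continuous and $\Gamma$-equivariant. For
$x\in\tC$ we have $s(Z)=x$ if and only if $Z\cap(B\oplus P)_x\neq0$.
\end{proposition}

\begin{proof}
Only the continuity needs an argument. If $Z_n\to Z$, then $X_{Z_n}\to X_Z$ in
$C^1$ on compact sets. If $s(Z)\in\tC$, then it is a non-degenerate zero, which
persists under perturbation. If $s(Z)\in\partial\Gamma$, then the trajectories
of $-X_{Z_n}$ from a fixed point follow that of $-X_Z$ for longer and longer
times. They are uniform quasi-geodesics, so $s(Z_n)\to s(Z)$ by the Morse
lemma.
\end{proof}

\section{The Anosov property}\label{sec:anosov}

The next result does not involve Higgs bundles.

\begin{proposition}\label{prop:criterion}
Let $\rho\colon\Gamma\to\PU(p,q)$ be a representation and let
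$s\colon\cD\to\oC$ be a continuous equivariant map. Assume that there are a
negative line $\ell\subset\bE$ and a point $o\in\tC$ such that $s(Z)=o$ for all
$Z\supset\ell$. Then $\rho$ is projective Anosov. If $\xi$ is its boundary map
and $\zeta\in\partial\Gamma$, then $s(Z)=\zeta$ if and only if
$Z\supset\xi(\zeta)$.
\end{proposition}

\begin{proof}
Let $\cP\subset\bP(\bE)$ be the compact set of lines on which $Q\leq0$. For
$v\in\cP$ and $\zeta\in\partial\Gamma$ we put
\[
\Sigma(v):=\{s(Z)\mid Z\in\cD,\ Z\supset v\},\qquad
\Lambda(\zeta):=\{v\in\cP\mid\Sigma(v)=\{\zeta\}\}.
\]
Every non-positive subspace is contained in an element of $\cD$. In particular
$\Sigma(v)$ is non-empty, and
\begin{equation}\label{eq:transverse}
\Sigma(v)\cap\Sigma(v')=\emptyset\quad\Longrightarrow\quad
v\text{ and }v'\text{ are not orthogonal.}
\end{equation}

{\em Step 1: $\Sigma$ is continuous for the Hausdorff topology.}
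Since $\cD$ is compact, it is enough to show that if $v_n\to v$ and
$Z\supset v$, then there are $Z_n\supset v_n$ in $\cD$ with $Z_n\to Z$. Fix an
orthogonal splitting $\bE=V\oplus W$ into a positive and a negative subspace.
After applying unitary maps of $W$ that tend to the identity, we may assume
that $v_n$ and $v$ are spanned by $(u_n,w)$ and $(u,w)$, with $|w|=1$ and
$u_n\to u$. With respect to $W=\bC w\oplus w^\perp$, the subspace $Z$ is the
graph of a contraction $\big(u,(1-uu^*)^{1/2}Y\big)$, where $\|Y\|\leq1$. We
take for $Z_n$ the graph of $\big(u_n,(1-u_nu_n^*)^{1/2}Y\big)$.

{\em Step 2: limits of group elements.}
Let $\gamma_no\to\zeta$ and $\gamma_n^{-1}o\to\zeta'$, with
$\zeta,\zeta'\in\partial\Gamma$. Then $\gamma_n$ converges to $\zeta$ uniformly
on compact subsets of $\oC\setminus\{\zeta'\}$. Let $g_n\in\U(p,q)$ lift
$\rho(\gamma_n)$.

We have $\|g_n\|\to\infty$. Otherwise we could find elements
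$\gamma_n^{-1}\gamma_{m_n}$ that leave every finite subset of $\Gamma$ while
their images under $\rho$ tend to $1$. This would contradict the continuity of
$\Sigma$ at $\ell$.

After passing to a subsequence, $g_n/\|g_n\|$ converges to some $M\neq0$. Then
$g_n^{-1}/\|g_n\|$ converges to the $Q$-adjoint $M^\dagger$, and
$MM^\dagger=M^\dagger M=0$. In particular $\im M$ and $\im M^\dagger$ are
isotropic. Consider
\[
\cU:=\{u\in\cP\mid\zeta'\notin\Sigma(u)\}.
\]
This set is open in $\cP$ and contains a neighborhood of $\ell$ in $\bP(\bE)$,
so $M$ does not vanish on it identically. If $u\in\cU$ and $Mu\neq0$, then
$\Sigma(Mu)=\lim\gamma_n\Sigma(u)=\{\zeta\}$, that is, $Mu\in\Lambda(\zeta)$.
The same argument for $\gamma_n^{-1}$ gives a line $k\in\Lambda(\zeta')$
contained in $\im M^\dagger$. By \eqref{eq:transverse}, no $u\in\cU$ is
orthogonal to $k$. Hence $Mu\neq0$ for all $u\in\cU$.

Furthermore $M\colon\cU\to\bP(\im M)$ is an open map. Indeed, let $u\in\cU$.
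Since $k$ is null and not orthogonal to $u$, any vector close to a generator of
$u$ can be made non-positive by adding a small element of $k$. This does not
change its image, because $Mk=0$. We conclude that
\begin{equation}\label{eq:open}
M(\cU)\text{ is a non-empty open subset of }\bP(\im M),\text{ and }
M(\cU)\subset\Lambda(\zeta).
\end{equation}

{\em Step 3: $\Lambda(\zeta)$ is a single line.}
Given $\zeta$, choose $\gamma_n$ such that the points $\gamma_no$ tend to
$\zeta$ and stay at bounded distance from a geodesic ray. After passing to a
subsequence we are in the situation of Step 2, and $\gamma_n^{-1}\zeta$
converges to a point $\zeta''\neq\zeta'$. Let $v\in\Lambda(\zeta)$. Any limit
point $u$ of $g_n^{-1}v$ lies in $\Lambda(\zeta'')\subset\cU$. So $Mu\neq0$,
and therefore $v=Mu$. This shows that $\Lambda(\zeta)=M(\cU)$.

By Step 1 the set $\Lambda(\zeta)$ is closed, so \eqref{eq:open} forces
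$\Lambda(\zeta)=\bP(\im M)$. By \eqref{eq:transverse} this projective space
does not meet the hyperplane $\ell^\perp$. It is therefore a single null line,
which we call $\xi(\zeta)$.

{\em Step 4: conclusion.}
The map $\xi$ is equivariant. Its graph is closed by Step 1, so it is
continuous. By \eqref{eq:transverse} its values at distinct points are not
orthogonal. For an arbitrary sequence as in Step 2, \eqref{eq:open} now shows
that $\im M=\xi(\zeta)$. So $\rho$ is projective Anosov by
Theorem~\ref{thm:KLP}.

If $Z\supset\xi(\zeta)$, then $s(Z)=\zeta$ by the definition of
$\Lambda(\zeta)$. Conversely, suppose that $s(Z)=\zeta$ and
$Z\not\supset\xi(\zeta)$. As $Z$ is maximal among non-positive subspaces, it is
not contained in $\xi(\zeta)^\perp=\ker M^\dagger$. For the sequence of Step 3,
any limit point $Z'$ of $g_n^{-1}Z$ then contains
$\im M^\dagger=\xi(\zeta')$. So $s(Z')=\zeta'$. But equivariance gives
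$s(Z')=\zeta''$, a contradiction.
\end{proof}

\begin{theorem}\label{thm:anosov}
Let $E$ be an admissible Higgs bundle without a direct summand as in
Lemma~\ref{lem:estimates}\textup{(2)}. Then its monodromy is projective Anosov.
This applies to every stable admissible Higgs bundle, unless $p=q=2$ and $\psi$
is an isomorphism.

Moreover, a subspace $Z\in\cD$ that contains none of the lines $\xi(\zeta)$
meets $(B\oplus P)_x$ for exactly one $x\in\tC$. In particular the symmetric
space of $\U(p,q)$ is the disjoint union of the complex hypersurfaces
$\{Z\mid Z\cap(B\oplus P)_x\neq0\}$ for $x\in\tC$.
\end{theorem}

\begin{proof}
Lemma~\ref{lem:estimates}(1) holds, so Proposition~\ref{prop:source} provides a
map $s$. We apply Proposition~\ref{prop:criterion} to it, with any $o\in\tC$
and $\ell=B_o$. The last assertion follows because a negative definite subspace
contains no null line. If $E$ is stable, then $(\beta,\delta)\neq0$. A summand
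as in Lemma~\ref{lem:estimates}(2) then has rank $4$ and is equal to $E$.
\end{proof}

\section{Application to the components of the $\PU(p,q)$-character variety}

\begin{theorem}\label{thm:main}
Let $g\geq2$, $p\geq q\geq1$ and $p+q\geq3$. Every connected component of
$\Hom(\Gamma,\PU(p,q))$ contains an Anosov representation. Every non-maximal
component contains a projective Anosov representation that is the monodromy of
a polystable chain on $C$.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:components} it suffices to realize every class $[a,b]$ with
$|\tau|\leq qh$. Passing to the dual changes the sign of $\tau$, so we may
assume that $\tau\geq0$.

If $\tau=qh$, then $q\mu$ and $(p-q)\mu$ are integers. Choose polystable
bundles $F$ and $F'$ of slope $\mu$ and of ranks $q$ and $p-q$. Consider
$F\otimes(K^{1/2}\oplus K^{-1/2})\oplus F'$, with the Fuchsian Higgs field on
the first summand. Its monodromy has the singular values of a Fuchsian
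representation, each repeated $q$ times, and $p-q$ singular values equal to
$1$. It is thus $P_q$-Anosov.

From now on let $0\leq\tau<qh$. If $q\geq2$, choose $t\in[0,1)$ with
$\mu+t\in\bZ$. If $q=1$, put $t=h-\tau$. We prescribe the degrees
\[
\deg A=\mu+t+h,\quad\deg B=\mu+t-h,\quad\deg P=a-\deg A,\quad\deg N=b-\deg B.
\]
These are integers, and $\deg N=0$ if $q=1$. The excesses are
\[
e(A)=t+h,\quad e(B)=t-h,\quad e(P)=\tau-h-t,\quad e(N)=h-\tau-t .
\]
With these degrees, any non-zero map $\alpha\colon A\to B\otimes K$ is an
isomorphism.

{\em Case 1 ($\tau+t\leq h$):}
We look for a chain $N\to A\to B\to P$, in which $N$ is omitted if $q=1$. The
partial sums in (C1) are $\tau-h-t$, $\tau-2h$ and $-e(N)$, and all are
non-positive. Condition (C0) for $A,B$ holds with equality. The remaining
instances of (C0), (C2) and (C3) follow from
\[
e(B)-e(P)=2t-\tau<2h,\qquad e(N)-e(A)=-\tau-2t<2h .
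\]
These inequalities hold unless $q=1$ and $\tau=0$. Apart from this exception,
Theorem~\ref{thm:chains} gives a polystable chain. In the exceptional case
$\mu$ is an integer, and we take the chain
$K\to\cO\to K^{-1}\oplus\cO^{p-2}$ tensored with a line bundle of degree $\mu$.

We have $\alpha\neq0$, since otherwise $B\oplus P$ would be a direct summand of
excess $\tau-2h\neq0$. So the chain is admissible with $\psi=0$, and
Theorem~\ref{thm:anosov} applies.

{\em Case 2 ($\tau+t>h$):}
Here $q\geq2$, and we look for a chain $A\to B\to P\to N$. The partial sums in
(C1) are $e(N)$, $-2t$ and $-e(A)$, and all are non-positive. Again (C0) for
$A,B$ holds with equality. The remaining instances of (C0), (C2) and (C3)
follow from
\begin{gather*}
e(B)-e(P)=2t-\tau<2h,\qquad e(P)-e(N)=2(\tau-h)<2h(q-1),\\
\big(e(B)-e(P)-2h\big)+\big(e(B)-e(N)-4h\big)=4t-8h<0 .
\end{gather*}
So there is a polystable chain $E$ with these invariants. It is admissible,
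because $e(A)\neq0$ implies $\alpha\neq0$. By Theorem~\ref{thm:anosov} we are
done, unless $E$ has a summand $S=A\oplus B\oplus P_1\oplus N_1$ as in
Lemma~\ref{lem:estimates}(2). We assume that it has one, and we construct
another admissible chain with the same invariants that has none.

Suppose first that $t=0$. Then $0<\tau-h<(q-1)h$. By
Theorem~\ref{thm:triples} there is a stable triple $P\to N\otimes K$ with the
prescribed ranks and degrees. We take its direct sum with an isomorphism
$A\to B\otimes K$, which has the same slope $\mu$. If
Lemma~\ref{lem:estimates}(2) held for this sum, stability would force $P_1=P$
and $N_1=N$. This would give $\tau=qh$, which we have excluded.

Now let $t>0$. Then $\beta\neq0$, since $e(A\oplus B)=2t\neq0$. So $P_1$ and
$N_1$ are line bundles. The degree $4\mu$ of $S$ equals
$2(\deg A+\deg P_1)-4h$, which is even. Hence $t=\frac12$, and the four line
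bundles in $S$ have excesses
\[
h+\tfrac12,\qquad\tfrac12-h,\qquad h-\tfrac12,\qquad-h-\tfrac12 .
\]
All three maps in $S$ are non-zero, so $S$ is stable. Its complement is a
polystable triple $E'=(P'\to N'\otimes K)$ of ranks $p-2$ and $q-2$. The Toledo
invariant $\tau'=\tau-2h$ of $E'$ satisfies $0\leq\tau'<(q-2)h$. In particular
$q\geq3$.

If $\tau'=0$, we replace $S$ by a chain $S'$ of line bundles with non-zero maps
and with excesses $h+\frac12$, $\frac12-h$, $h-\frac32$, $\frac12-h$. Such a
chain exists, because its three maps are required to have $0$, $4h-2$ and $2$
zeros, and it is stable. We replace $E'$ by a polystable triple of the same
ranks and slope with Toledo invariant $1$, which exists by
Theorem~\ref{thm:triples}. If Lemma~\ref{lem:estimates}(2) held for the new
direct sum, then $P_1$ would be the line bundle that contains the image of
$\beta$. This is the third term of $S'$, on which $\psi$ has zeros, a
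contradiction.

If $\tau'>0$, we may choose $E'$ stable by Theorem~\ref{thm:triples}. We claim
that $S\oplus E'$ deforms to a stable chain. For chains $F$ and $F'$, the
groups $\operatorname{Ext}^i(F,F')$ are the hypercohomology groups of
\[
\textstyle\bigoplus_i\mathcal{H}om(F_i,F'_i)\longrightarrow
\bigoplus_i\mathcal{H}om(F_i,F'_{i-1}\otimes K),
\]
and we write $\chi(F,F')$ for the Euler characteristic. By Serre duality,
$\operatorname{Ext}^2(F,F')$ is dual to the space of maps of Higgs bundles
$F'\to F$ that raise the index by one. For $F,F'\in\{S,E'\}$ such a map is zero
or an isomorphism, by stability. It cannot be an isomorphism, because $S$ has
four non-zero terms and $E'$ has two. Thus the stack of chains is smooth at
$S$, at $E'$ and at $S\oplus E'$. Using $P_1\cong N_1\otimes K$ we compute
\begin{align*}
\chi(E',S)&=\chi\big(\mathcal{H}om(N',N_1)\big)
=\tau'-(q-2)\big(2h+\tfrac12\big)<0,\\
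\chi(S,E')&=(p-2)(\deg B-\deg P_1-2h)=(p-2)(1-4h)<0 .
\end{align*}
Every chain near $S\oplus E'$ is semistable. If it is not stable, then it is an
extension of a deformation of $S$ by a deformation of $E'$, or the other way
round. These two loci have codimension at least $-\chi(E',S)$ and
$-\chi(S,E')$, respectively. This proves the claim. The resulting stable chain
is admissible and has rank greater than $4$, so Theorem~\ref{thm:anosov}
applies to it.
\end{proof}

\begin{remark}
The hypothesis $p+q\geq3$ is necessary by \cite{Gol}. The choice of parabolic
subgroup also matters: for $p=q$, the Toledo invariant of a $P_q$-Anosov
representation is a multiple of $h$ \cite[Theorem C]{KN}. We do not determine
here which components contain $P_k$-Anosov representations for the other values
$k\geq2$.
\end{remark}

\end{document}
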